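\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\OO}{\mathcal{O}}
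\newcommand{\NN}{\mathscr{N}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\fs}{\mathsf{s}}
\newcommand{\ft}{\mathsf{t}}
\newcommand{\fz}{\mathsf{z}}

\title[Microlocal tunneling for polynomial symbols]{Microlocal tunneling in one dimension\\ for generic polynomial symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Weyl quantization of an even elliptic polynomial of arbitrary degree in $(x,\xi)$ with two non-degenerate wells. Assuming only that the complex energy curve is smooth away from the wells and transverse at infinity, we prove an asymptotic formula for the splitting of every low-lying pair of eigenvalues. It is a finite and non-empty sum over complex instantons, with explicit amplitudes and integer multiplicities, and it follows from an exact quantization condition. Neither the existence of an instanton nor that of an Agmon weight is assumed.
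\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

For a Schr\"odinger operator with a symmetric double well, the gap between the two lowest eigenvalues is exponentially small, and its asymptotics has been known since the works of Harrell \cite{Har80}, Simon \cite{Sim84} and Helffer--Sj\"ostrand \cite{HS84}. Much less is known when $\xi^2+V(x)$ is replaced by a general symbol $p(x,\xi)$, even in one dimension, although this is the problem to which the study of magnetic wells leads. Physicists expect a sum of contributions of complex trajectories joining the wells, called instantons \cite{Wil86}. Deciding which trajectories contribute, and with which multiplicities, is delicate even at the heuristic level, see \cite{GM26}.

On the rigorous side, exponential upper bounds hold for large classes of symbols \cite{MS99,Nak98}. Asymptotic formulas are available for the Harper and Klein--Gordon operators \cite{HS88,HP94} and for a class of difference operators \cite{KR18}. Duraffour and Raymond \cite{DR24} obtained one for the symbols $a(\xi)+hb(x,\xi)$, and they pointed out the lack of a general result when $x$ and $\xi$ are mixed. Their method was extended in \cite{FGMR25} to magnetic wells joined by a suitable complex path. In all these works, the hypotheses single out the relevant trajectory in advance, and this trajectory provides an optimal Agmon weight.

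In the present article, we treat generic polynomial symbols of any degree, with no hypothesis on the trajectories. We prove that some instantons always contribute, that their multiplicities are integers, and that they give the asymptotics of the splitting. To our knowledge, not even an exponential lower bound was known in this generality.

\subsection{Framework, heuristics and main results}

Let $p$ and $q$ be real polynomials on $\R^2$, invariant under $\sigma:(x,\xi)\mapsto(-x,-\xi)$, with $\deg p=d$ and $\deg q\leq d-2$. We denote by $p_d$ the homogeneous part of degree $d$ of $p$, and we consider the semiclassical Weyl quantization
\[\mathscr{L}_h=\mathrm{Op}^w_h(p+hq)\,.\]

\begin{assumption}\label{hyp.real}
The polynomial $p_d$ is positive on $\R^2\setminus\{0\}$. The polynomial $p$ is non-negative and vanishes at exactly two points $\pm\rho\in\R^2$, which are non-degenerate minima.
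\end{assumption}

Then $d\geq 4$ is even, and $\mathscr{L}_h$ is selfadjoint with compact resolvent. For $n\in\N=\{0,1,\dots\}$, let
\[\omega=\sqrt{\det\mathrm{Hess}\,p(\rho)}\,,\qquad \mu_n=q(\rho)+\omega\left(n+\tfrac12\right).\]
By the harmonic approximation (see \cite{Sj92} and \cite[Chapter 14]{DS99}), the spectrum below $Ch$ consists of pairs of eigenvalues $\lambda_n^\pm=h\mu_n+o(h)$, where $\lambda_n^+$ has an even eigenfunction and $\lambda_n^-$ an odd one. Their splitting is governed by the complex curve
\[\Sigma=\{(x,\xi)\in\C^2: p(x,\xi)=0\}\,.\]

\begin{assumption}\label{hyp.complex}
The polynomial $p_d$ has no repeated factor, and $\pm\rho$ are the only singular points of $\Sigma$.
\end{assumption}

By Bertini's theorem, this condition is open and dense among the polynomials of degree $d$ satisfying Assumption \ref{hyp.real}. An example is $p=(x^2-1)^2+\xi^2+\xi^4$.

Let us explain why weights depending on $x$ cannot be expected to suffice. Each root $\xi(x)$ of $p(x,\cdot)$ carries a WKB solution, with local decay rate $\Im\xi(x)/h$. At $x=0$, the set of roots is invariant under $\xi\mapsto-\overline\xi$. Unless the lowest root in the upper half-plane is purely imaginary, two sheets of $\Sigma$ thus share the slowest rate. This is an open condition, satisfied in the example. The WKB solutions issued from the two wells may then arrive on different sheets, in which case their interaction vanishes to all orders. The splitting comes from further exponentially small transitions between the sheets, which depend on the global geometry of $\Sigma$.

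We now define the instantons and their amplitudes. The time form $\dd\tau=\dd x/\partial_\xi p=-\dd\xi/\partial_xp$ is holomorphic on $\Sigma\setminus\{\pm\rho\}$. Two conjugate branches of $\Sigma$ cross at $\rho$. We call $a$ the one whose slope $\dd\xi/\dd x$ has positive imaginary part, and $b$ the other one. Let $\CC$ be the quotient by $\sigma$ of the normalization of $\Sigma$. The two branches define two points $a,b\in\CC$. The forms $\xi\dd x$ and $\dd\tau$ descend to $\CC$, and $i\omega\dd\tau$ has residues $1$ at $a$ and $-1$ at $b$. We let
\[H=H_1(\CC,\{a,b\};\Z)=H_1(\Sigma/\sigma;\Z)\,,\qquad \partial\gamma=k(\gamma)(b-a)\,.\]
The double covering $\Sigma\to\Sigma/\sigma$ gives each $\gamma\in H$ a parity $\varpi(\gamma)\in\{0,1\}$. A path from $a$ to $b$ has $k=1$, and it is odd exactly when it lifts to a path of $\Sigma$ going from one well to the other. For $\gamma\in H$, we set
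\[S_\gamma=\int_\gamma\xi\,\dd x\,,\qquad I_\gamma(q)=\int_\gamma(q-q(\rho))\,\dd\tau\,.\]
We define a character $\gamma\mapsto C_\gamma\in\C^*$ by letting $C_\gamma=\exp(i\omega\int_\gamma\dd\tau)$ for a loop avoiding $a$ and $b$ and, for a path from $a$ to $b$,
\[C_\gamma=\lim_{P\to a,\;P'\to b}\ i\det(P-\rho,P'-\rho)\exp\left(i\omega\int_P^{P'}\dd\tau\right),\]
where $P,P'$ run along the path and are represented by points of $\Sigma$ close to $\rho$. We fix a square root of each $C_\gamma$ and we let
\begin{equation}\label{eq.amplitude}
\mathsf{A}_{\gamma,n}(h)=\left(\frac{\sqrt{2\pi}}{n!}\right)^{k(\gamma)}\left(\frac{C_\gamma}{h^{k(\gamma)}}\right)^{n+\frac12}e^{-iI_\gamma(q)}\,e^{iS_\gamma/h}\,.
\end{equation}

\begin{theorem}[Tunneling formula]\label{thm.main}
Under Assumptions \ref{hyp.real} and \ref{hyp.complex}, there exist $\mathsf{S}>0$, a finite and non-empty set $\mathscr{G}\subset H$ of odd classes satisfying $k(\gamma)\geq1$ and $\Im S_\gamma=\mathsf{S}$, and non-zero integers $(N_\gamma)_{\gamma\in\mathscr{G}}$ such that, for all $q$ and all $n\in\N$,
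\[\lambda_n^--\lambda_n^+=\frac{h\omega}{\pi}\sum_{\gamma\in\mathscr{G}}N_\gamma\,\mathsf{A}_{\gamma,n}(h)\,(1+\OO(h))\,.\]
\end{theorem}

In particular, with $\mathsf{k}=\max_{\mathscr{G}}k(\gamma)$, we have
\begin{equation}\label{eq.trigo}
\lambda_n^--\lambda_n^+=h^{1-\mathsf{k}(n+\frac12)}e^{-\mathsf{S}/h}\left(f_n(1/h)+\OO(h^{\frac12})\right),
\end{equation}
where $f_n$ is a trigonometric polynomial whose frequencies are among the $\Re S_\gamma$. The instantons do not cancel each other identically, apart from exceptional cases.

\begin{corollary}[Optimality]\label{cor.optimal}
For every $p$ and almost every $q$, and also for almost every $p$ and every $q$, none of the $f_n$ is identically zero. In these cases,
\[\limsup_{h\to0}h\ln|\lambda_n^--\lambda_n^+|=-\mathsf{S}\,.\]
More precisely, for all $\eta>0$ there is $c>0$ such that $|\lambda_n^--\lambda_n^+|\geq ch^{1-\mathsf{k}(n+\frac12)}e^{-\mathsf{S}/h}$ when $1/h$ is large and avoids a set whose measure in each unit interval is at most $\eta$.
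\end{corollary}

Theorem \ref{thm.main} is the leading order of the following identity, which contains all the exponentially small corrections.

\begin{theorem}[Exact quantization condition]\label{thm.exact}
Under Assumptions \ref{hyp.real} and \ref{hyp.complex}, there exist integers $(n_\gamma)_{\gamma\in H}$ with the following properties. They vanish unless $k(\gamma)\geq1$ and $\Im S_\gamma>0$, and only finitely many are non-zero below any given value of $\Im S_\gamma$. For all $q$ and $n$, and for $h$ small enough, there exist functions $\nu(\mu,h)$ and $X_\gamma(\mu,h)$, holomorphic in $\mu\in D(\mu_n,\omega/4)$ and multiplicative in $\gamma$, with
\[\nu=n+\frac{\mu-\mu_n}{\omega}+\OO(h)\,,\qquad X_\gamma=h^{-k(\gamma)(\nu+\frac12)}e^{iS_\gamma/h}\left(c_\gamma(\mu)+\OO(h)\right),\]
such that $\lambda_n^\pm/h$ is the unique solution in this disc of
\begin{equation}\label{eq.exact}
e^{2\pi i\nu(\mu,h)}=1+\sum_{\gamma}(\pm1)^{\varpi(\gamma)}n_\gamma X_\gamma(\mu,h)\,.
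\end{equation}
The series converges absolutely and uniformly.
\end{theorem}

For Schr\"odinger operators with polynomial potentials, conditions of this kind go back to Voros \cite{Vor83}, Zinn-Justin (see \cite{ZJJ04}) and Delabaere--Dillinger--Pham \cite{DDP97}, where $\nu$ and $X_\gamma$ are Borel sums. Ours depend on auxiliary choices, and we prove no summability statement.

When one sheet dominates along the real axis, we recover a formula of the familiar type.

\begin{proposition}\label{prop.dominated}
Assume in addition that $\rho=(x_r,\xi_r)$ with $x_r>0$ and that, for all $x\in(-x_r,x_r)$, exactly one root $\xi_*(x)$ of $p(x,\cdot)$, counted with multiplicity, has the smallest positive imaginary part. Then $\mathscr{G}$ is reduced to the class $\gamma_*$ of the path $x\mapsto(x,\overline{\xi_*(x)})$ from $\rho$ to $-\rho$, with $N_{\gamma_*}=\pm1$ and $\mathsf{S}=\int_{-x_r}^{x_r}\Im\xi_*\,\dd x$.
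\end{proposition}

\begin{remark}
In general, we have no closed formula for $\mathscr{G}$. Each $n_\gamma$ is obtained from $\Sigma$ by finitely many steps of the iterations of Sections \ref{sec.gluing} and \ref{sec.formal}. We do not know whether $k(\gamma)\geq2$ can occur in $\mathscr{G}$. Note also that the bounded symbols of \cite{DR24} are not in our class.
\end{remark}

\subsection{Organization and strategy}

In Section \ref{sec.wkb}, we write the eigenvalue equation as a first order system belonging to a finite-dimensional family, with parameter $\beta$. We construct WKB solutions in the complex plane, together with Airy and Weber models near the turning points. This part is classical.

For equations of order at least three, the Stokes lines issued from the turning points cross and generate new ones, possibly without end \cite{BNR82,AKT94}. The resulting object is the spectral network of Gaiotto--Moore--Neitzke \cite{GMN13}. Kuwagaki \cite{Kuw24} proved its generic existence and stated its relation to exact solutions as a conjecture. In Section \ref{sec.gluing}, we borrow from these works, and from \cite{KS06}, the idea of cancelling unwanted monodromies by corrections of increasing action. However, we follow no Stokes line. All the corrections live on one finite graph, and they solve a fixed point equation in a ring of convergent series with integer coefficients. The geometric input is the maximum principle.

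In Section \ref{sec.exact}, we correct the glued solutions by a small norm argument in the spirit of \cite{DZ93}. They become exact solutions of the system with a slightly different parameter $\Phi_h(\beta)$. We then invert $\Phi_h$, as in Kitaev's justification of the isomonodromy method \cite{Kit89}.

Section \ref{sec.inter} contains the proofs of the main results. The key step is Proposition \ref{prop.nonzero}, which states that odd classes do occur in \eqref{eq.exact}. It uses the exactness of \eqref{eq.exact}, and the values of $\beta$ that do not come from any operator $\mathscr{L}_h$. The appendices gather elementary facts on series and periods.

\section{A first order system and WKB constructions}\label{sec.wkb}

\subsection{Reduction to a system}

Rotations of $\R^2$ are quantized by unitary operators commuting with parity, and they preserve the quantities in \eqref{eq.amplitude}. We may therefore use the following lemma.

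\begin{lemma}\label{lem.position}
The curve $\Sigma$ is irreducible. After an arbitrarily small rotation and an exchange of $\pm\rho$ if necessary, we have $\rho=(x_r,\xi_r)$ with $x_r>0$, the polynomial $p(x,\cdot)$ has at least $d-1$ distinct roots for all $x\in\C$, and it has $d$ distinct roots for all real $x\neq\pm x_r$.
\end{lemma}

\begin{proof}
The only singular points of the projective closure of $\Sigma$ are two ordinary nodes. Two complementary unions of components would have an intersection number at least $d-1\geq3$, so that $\Sigma$ is irreducible. Hence only finitely many lines are bitangent, or inflectional, or contain a node and are tangent, or contain both nodes. We choose the vertical direction away from them. A real line tangent at a smooth point, which is necessarily non-real, would also be tangent at the conjugate point.
\end{proof}

We call $x_c$ a \emph{turning point} if $p(x_c,\cdot)$ has a double root. If $\xi,\xi'$ are the colliding roots, $(\xi-\xi')^2$ vanishes at $x_c$ to the order $\varkappa=2$ if $x_c=\pm x_r$, and $\varkappa=1$ otherwise. We write $p_d=c_0\prod_{j=1}^d(\xi-\theta_jx)$. The $\theta_j$ are distinct and non-real, and half of them lie in the upper half-plane. Let
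\[\Theta=\mathrm{diag}(\theta_j)\,,\qquad J=\mathrm{diag}((-1)^{j-1})\,,\qquad\mathfrak{B}=\{\beta\in M_d(\C):J\beta J=-\beta\}\,.\]
A function $u$ with values in $\C^d$ has \emph{parity} $\pm$ if $u(-x)=\pm Ju(x)$.

\begin{lemma}\label{lem.system}
There exist $B_0\in\mathfrak{B}$, independent of $q$, and a polynomial map $(\mu,h)\mapsto\beta(\mu,h)\in\mathfrak{B}$ such that, with $A_0(x)=\Theta x+B_0$:
\begin{enumerate}[\rm (i)]
\item $p=c_0\det(\xi-A_0(x))$, and the eigenvectors of $A_0(x)$ have a non-zero first component;
\item $u\mapsto u_1$ is a parity preserving bijection from the solutions of $hD_xu=(A_0+h\beta(\mu,h))u$ onto those of $(\mathscr{L}_h-h\mu)u_1=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider matrices $B$ with $B_{j,j+1}=1$ and $B_{jk}=0$ for $k>j+1$. The system $hD_xu=(\Theta x+B)u$ reads
\[u_{j+1}=(hD_x-\theta_jx)u_j-\sum_{k\leq j}B_{jk}u_k\quad(1\leq j\leq d)\,,\qquad u_{d+1}=0\,.\]
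It is equivalent to a scalar equation $P_Bu_1=0$. Give $B_{jk}$ the weight $j-k+1$. For $1\leq l\leq d$, the part of degree $d-l$ of the Weyl symbol of $P_B$ is
\[-\sum_{k=1}^{d-l+1}B_{k+l-1,k}\prod_{i\notin[k,k+l-1]}(\xi-\theta_ix)\]
plus a polynomial in $h$ and in the entries of weight less than $l$. These $d-l+1$ products form a basis of the homogeneous polynomials of degree $d-l$. Indeed, only the first one is not divisible by $\xi-\theta_1x$, and we conclude by dividing and iterating. Thus $c_0P_B=\mathscr{L}_h-h\mu$ has a unique solution $B=B_0+h\beta(\mu,h)$. As $p$ and $q$ are even, the entries of odd weight vanish by induction, so that $B\in\mathfrak{B}$. The same elimination with $h=0$ gives (i).
\end{proof}

From now on, we study the system
\begin{equation}\label{eq.system}
hD_xu=Au\,,\qquad A(x)=A_0(x)+h\beta\,,
\end{equation}
where $\beta$ varies in an arbitrary fixed open ball $\mathscr{U}\subset\mathfrak{B}$. All the objects will be holomorphic in $\beta$ and all the estimates uniform in $\beta$. Note that $A(-x)=-JA(x)J$.

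\subsection{WKB solutions and connection formulas}

Let $\Sigma^\circ=\Sigma\cap\{\partial_\xi p\neq0\}$ and $\CC^\circ=\Sigma^\circ/\sigma$. Near a point of $\Sigma^\circ$, $\xi(x)$ is a simple eigenvalue of $A_0(x)$, with spectral projection $\Pi(x)$ and a holomorphic eigenvector $e_0(x)$. There are unique formal series $e=e_0+he_1+\cdots$ and $\xi+h\xi^{(1)}+\cdots$ such that $\Pi e_j=0$ for $j\geq1$ and
\begin{equation}\label{eq.formal}
(A-hD_x)e=(\xi+h\xi^{(1)}+\cdots)e\,.
\end{equation}
We call \emph{WKB solutions} the constant multiples of
\[\psi=(e_0+he_1+h^2e_2)\exp\left(\frac ih\int(\xi+h\xi^{(1)}+h^2\xi^{(2)})\,\dd x\right).\]
Their set does not depend on the choice of $e_0$, and it is stable under $\psi\mapsto J\psi(-\cdot)$. They thus form a local system of rank one on $\Sigma^\circ$, which descends to $\CC^\circ$.

Near infinity, we label the sheets by $\xi_j=\theta_jx+\OO(1)$ and we take $e_0$ holomorphic in $1/x$, equal at infinity to the $j$-th basis vector. The reduced resolvent of $A_0$ is $\OO(1/x)$, so that the $e_l$ and the $\xi^{(l)}$ are holomorphic at infinity. Hence, uniformly outside any neighborhood of the turning points, a matrix $\Psi$ made of one WKB solution per sheet is the product of a bounded matrix with bounded inverse by a diagonal matrix of exponentials, and
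\begin{equation}\label{eq.approx}
(hD_x\Psi)\Psi^{-1}=A+\OO(h^2)\,.
\end{equation}

\begin{proposition}[Connection formulas]\label{prop.connection}
Let $r>0$ be small enough and let $x_c$ be a turning point of order $\varkappa$. There exist a two-dimensional space $\mathscr{W}_c$ of holomorphic maps $D(x_c,2r)\to\C^d$ and points $y_k=y_{k+\varkappa+2}$, $k\in\Z$, in counterclockwise order on the circle $|x-x_c|=r$, with the following properties.
\begin{enumerate}[\rm (i)]
\item A basis of $\mathscr{W}_c$ and WKB solutions on the $d-2$ other sheets form an invertible matrix satisfying \eqref{eq.approx}.
\item There are $w_k\in\mathscr{W}_c$ and non-zero WKB solutions $\psi_k$ such that $w_k=\psi_k+\OO(h^2|\psi_k|)$ near the arc $[y_{k-1},y_{k+1}]$. The solution $\psi_k$ lives on one of the colliding sheets $\xi$, the solutions $\psi_{k\pm1}$ on the other one $\xi'$, and $\Im\int_{x_c}^{y_k}(\xi-\xi')\dd x>0$. The pair $(\psi_{k+\varkappa+2},w_{k+\varkappa+2})$ is a multiple of $(\psi_k,w_k)$.
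\item If $\varkappa=1$, the holonomy around the ramification point is $-1$, the $\psi_k$ are continuations of $\psi_0$ above the circle, $\psi_{k-1}=-\psi_{k+1}$ near $y_k$, and $w_{k-1}=-w_{k+1}+w_k$.
\item If $x_c=x_r$, then $y_0=x_r+r$ and $y_2=x_r-r$. The solutions $\psi_0$ and $\psi_1$ live on the branches $a$ and $b$, and their normalizations may be prescribed. We have $\psi_{k-1}=\psi_{k+1}$ near $y_k$ and $w_{k-1}=w_{k+1}+s_kw_k$, with
\[(s_0,s_1,s_2,s_3)=(t,s,-\zeta^{-1}t,-\zeta s)\,,\qquad\zeta=e^{2\pi i\nu}=1+st\,,\]
for some numbers $s$, $t$ and $\nu=\nu_0(\beta)+h\nu_1(\beta)$. The holonomies around $a$ and $b$ are $\zeta$ and $\zeta^{-1}$.
\end{enumerate}
\end{proposition}

We use this for one point in each pair $\pm x_c$, and we define the objects at the other point by symmetry.

Fix a basis $(\gamma_1,\dots,\gamma_g)$ of $H_1(\CC;\Z)$, represented by loops $\ell_j$ in $\CC^\circ$. Let $P_a,P_b$ be the points of the branches $a,b$ above $x_r+r$, and let $\ell_0$ be a path from $P_a$ to $P_b$ in $\Sigma^\circ$. Completed by two radial segments, it defines an even class $\gamma_0$ with $k(\gamma_0)=1$, and $(\gamma_0,\dots,\gamma_g)$ is a basis of $H$. In (iv), we choose $\psi_0$ with exponential factor $1$ at $P_a$, and we take for $\psi_1$ its continuation along $\ell_0$. We let $X_{\gamma_0}=t$ and, for $j\geq1$, we let $X_{\gamma_j}$ be the holonomy along $\ell_j$. By multiplicativity, this defines $X_\gamma$ whenever $k(\gamma)\geq0$.

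\begin{proposition}[Amplitudes]\label{prop.amplitudes}
We have
\[X_\gamma=h^{-k(\gamma)(\nu+\frac12)}e^{iS_\gamma/h}(c_\gamma(\beta)+\OO(h))\,,\qquad s=\OO\big(|h^{\nu+\frac12}e^{-iS_{\gamma_0}/h}|\big)\,,\]
with $c_\gamma$ holomorphic, and $t\neq0$ if $\Re\nu>-1$. Moreover $\nu_0(\beta(\mu,0))=n+(\mu-\mu_n)/\omega$ and, for some signs $\epsilon_\gamma$ independent of $n$ and $q$,
\begin{equation}\label{eq.cgamma}
c_\gamma(\beta(\mu_n,0))=\epsilon_\gamma\, i^{\varpi(\gamma)}\left(\sqrt{2\pi}/n!\right)^{k(\gamma)}C_\gamma^{n+\frac12}e^{-iI_\gamma(q)}\,.
\end{equation}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.connection}}

\subsubsection{Formal reduction}
Let $E_0(x)$ be a holomorphic basis of the spectral subspace of $A_0(x)$ associated with $\xi,\xi'$. As in \eqref{eq.formal}, there are formal series $E=E_0+hE_1+\cdots$ and $M=M_0+hM_1+\cdots$, of sizes $d\times2$ and $2\times2$, such that $(A-hD_x)E=EM$. Indeed, each step is a Sylvester equation for two matrices with disjoint spectra. If $hD_xv=Mv$, then $Ev$ solves \eqref{eq.system}. By Lemma \ref{lem.system} (i), $M_0(x_c)$ is not scalar, and we may choose $E_0$ so that its entry $(1,2)$ is not zero. Setting $v_1=M_{12}^{1/2}\exp(\frac{i}{2h}\int_{x_c}^x\tr M)\mathsf{u}$ and eliminating $v_2$, we get
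\[h^2\mathsf{u}''=(\mathsf{V}_0+h\mathsf{V}_1+\cdots)\mathsf{u}\,,\qquad\mathsf{V}_0=-(\xi-\xi')^2/4\,.\]
Following \cite{AKT91}, we set $\mathsf{u}=(z')^{-1/2}W(z)$, where $z=z_0(x)+hz_1(x)+\cdots$ and $h^2W''=\mathsf{V}^{\rm mod}W$, with
\[\mathsf{V}^{\rm mod}(z)=z\quad(\varkappa=1)\,,\qquad\mathsf{V}^{\rm mod}(z)=z^2/4-h(\nu+\tfrac12)\quad(\varkappa=2)\,.\]
Here $\nu=\nu_0+h\nu_1+\cdots$. With the Schwarzian derivative $\{z,x\}$, the equation to be solved is
\[(z')^2\mathsf{V}^{\rm mod}(z)-\tfrac{h^2}{2}\{z,x\}=\mathsf{V}_0+h\mathsf{V}_1+\cdots\,.\]
The order $0$ defines a local coordinate $z_0$ vanishing at $x_c$. At $x_r$, we take
\begin{equation}\label{eq.z0}
z_0^2=-2i\int_{x_r}^x(\xi_a-\xi_b)\,\dd x\,,\qquad z_0'(x_r)>0\,,
\end{equation}
which is real for real $x$. In the coordinate $z_0$, the order $j\geq1$ prescribes $2z_0\partial z_j+z_j$ if $\varkappa=1$, and $\frac{z_0}{2}(z_0\partial z_j+z_j)-\nu_{j-1}$ if $\varkappa=2$. Both equations are solved by power series on a fixed disc. We obtain formal solutions
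\begin{equation}\label{eq.model}
w[W]=\exp\left(\frac{i}{2h}\int_{x_c}^x\tr M\right)G(x,h)\begin{pmatrix}W(z)\\hW'(z)\end{pmatrix},
\end{equation}
where the leading term of $G$ is a basis of the spectral subspace. We truncate $G$, $\tr M$, $z$ and $h\nu$ after the order $h^2$, and we let $\mathscr{W}_c$ be the space of the $w[W]$, where $W$ solves the model equation exactly. This gives (i).

\subsubsection{Special functions}
We define $y_k$ by $\arg z_0(y_k)=2\pi k/(\varkappa+2)$, and we use the formulas of \cite[\S\S 9.2, 9.7, 12.2, 12.9]{NIST}.

If $\varkappa=1$, let $Z=h^{-2/3}z$ and $W_k=2\sqrt\pi\, e^{i\pi k/3}\mathrm{Ai}(e^{4i\pi k/3}Z)$. In the sector $|\arg Z+4\pi k/3|<\pi$, $W_k$ has an asymptotic expansion $Z^{-1/4}e^{-\frac23Z^{3/2}}(1+\cdots)$ which does not depend on $k$. We have $W_{k-1}+W_{k+1}=W_k$ and $W_{k+3}=-W_k$.

If $\varkappa=2$, let $Z=h^{-1/2}z$ and, in terms of parabolic cylinder functions,
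\[W_0=D_\nu(Z)\,,\qquad W_1=e^{-i\pi(\nu+1)/2}D_{-\nu-1}(-iZ)\,.\]
Let $W_{k+2}(Z)=e^{i\pi\nu}W_k(-Z)$ for even $k$, and $W_{k+2}(Z)=e^{-i\pi(\nu+1)}W_k(-Z)$ for odd $k$. In the sector $|\arg Z-k\pi/2|<3\pi/4$, $W_k$ has the expansion $Z^\nu e^{-Z^2/4}(1+\cdots)$ for even $k$, and $Z^{-\nu-1}e^{Z^2/4}(1+\cdots)$ for odd $k$. We have $W_{k-1}=W_{k+1}+\varsigma_kW_k$, with
\[\varsigma_0=\frac{i\sqrt{2\pi}}{\Gamma(\nu+1)}\,,\quad\varsigma_1=-\frac{\sqrt{2\pi}\,e^{i\pi\nu}}{\Gamma(-\nu)}\,,\quad\varsigma_2=-e^{-2\pi i\nu}\varsigma_0\,,\quad\varsigma_3=-e^{2\pi i\nu}\varsigma_1\,,\]
and $1+\varsigma_0\varsigma_1=e^{2\pi i\nu}$ by the reflection formula.

Inserting these expansions in the untruncated formula \eqref{eq.model}, we get formal solutions of \eqref{eq.system} near the circle. By uniqueness, they agree with those given by \eqref{eq.formal}, up to factors independent of $x$. Comparing the monodromies order by order gives the stated holonomies. These hold exactly, since $h\nu$ and the exponent of $\psi$ are truncated at the same order. After truncation, we also find constants $\alpha_k\neq0$ such that $w_k:=\alpha_kw[W_k]=\psi_k+\OO(h^2|\psi_k|)$. If $\varkappa=1$, $\alpha_k$ does not depend on $k$. If $\varkappa=2$, it only depends on the parity of $k$, and
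\begin{equation}\label{eq.st}
t=\varsigma_0\alpha_1/\alpha_0\,,\qquad s=\varsigma_1\alpha_0/\alpha_1\,.
\end{equation}
Finally, $W_k$ is recessive at $y_k$, which is the inequality in (ii). \qed

\subsection{Proof of Proposition \ref{prop.amplitudes}}

Near $x_r+r$, up to factors $1+\OO(h)$, the first components of $w[W_0]$ and $w[W_1]$ are
\[h^{-\frac\nu2}z_0^{\nu_0}g_a\,e^{\frac ih\int_{x_r}^x\xi_a}\,,\qquad h^{\frac{\nu+1}2}z_0^{-\nu_0-1}g_b\,e^{\frac ih\int_{x_r}^x\xi_b}\,.\]
Here $g_a$ and $g_b$ are holomorphic on $D(x_r,2r)$. They are equal at $x_r$, because $hW'/W=\mp z_0/2+\OO(h)$. Their common value is the first component of an eigenvector of $A_0(x_r)$, hence it is not zero. With \eqref{eq.st}, this gives the general form of $t$ and $s$. That of the holonomies is clear from the definition of $\psi$.

Take now $\beta=\beta(\mu,0)$. By Lemma \ref{lem.system} and the transport equation for $\mathscr{L}_h-h\mu$, the first component of a WKB solution is, to leading order, a multiple of
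\begin{equation}\label{eq.scalar}
(\partial_\xi p)^{-\frac12}\exp\left(\frac ih\int\xi\,\dd x+i\int(\mu-q)\,\dd\tau\right).
\end{equation}
Comparing the powers of $x-x_r$ on the branch $a$, we get $\nu_0+\frac12=(\mu-q(\rho))/\omega$.

Let $\mu=\mu_n$. Since $\partial_\xi p$ is odd, its square root is multiplied by $\pm i^{\varpi(\gamma_j)}$ along $\ell_j$. This proves \eqref{eq.cgamma} for $\gamma_j$, $j\geq1$. For $\gamma_0$, let $P,P'$ be the points of the branches $a,b$ above $x\in(x_r,x_r+r]$. The leading coefficient of $\alpha_1/\alpha_0$ is
\[z_0^{2n+1}\,\frac{g_a}{g_b}\left(\frac{\partial_\xi p(P)}{\partial_\xi p(P')}\right)^{\frac12}\exp\left(i\int_P^{P'}(\mu_n-q)\,\dd\tau\right),\]
which does not depend on $x$. As $x\to x_r$, the square root tends to $\pm i$, and $z_0^2\sim i\det(P-\rho,P'-\rho)$ by \eqref{eq.z0}. The limit is $\pm iC_{\gamma_0}^{n+1/2}e^{-iI_{\gamma_0}(q)}$, and it remains to multiply by $\varsigma_0=i\sqrt{2\pi}/n!$. All the signs depend only on the paths and on the chosen square roots. \qed

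\section{Gluing the WKB solutions}\label{sec.gluing}

This section is algebraic, and its constructions do not depend on $h$, $\beta$ or $q$. Its aim is Proposition \ref{prop.gluing}.

\subsection{Formal WKB solutions}

We consider the monomials $m=[\gamma]\fz^j\fs^l$, where $\gamma\in H$ satisfies $k(\gamma)\geq0$, $j\in\Z$ and $l\in\N$. We set $[\gamma][\gamma']=[\gamma+\gamma']$ and $\ft=[\gamma_0]$, and we impose no other relation. The \emph{length} $|m|$ is the sum of the absolute values of the exponents of $m$ in the generators $[\gamma_0],\dots,[\gamma_g],\fz,\fs$. Its \emph{parity} is that of $\gamma$, and its \emph{weight} is
\[\mathsf{w}(m)=\Im S_\gamma-l\Im S_{\gamma_0}\,.\]
For a formal series $f=\sum f_mm$ with integer coefficients, we let
\[\|f\|_T=\sum_m|f_m|\,2^{|m|}e^{-T\mathsf{w}(m)}\,,\qquad v(f)=\inf\{\mathsf{w}(m):f_m\neq0\}\,.\]
The series with $\|f\|_T<\infty$ form a complete normed ring $\NN_T$, and we let $\NN=\bigcup_{T>0}\NN_T$. We denote by $f\mapsto f^\sharp$ the automorphism changing the sign of the odd monomials.

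The \emph{evaluation} is defined by $X([\gamma]\fz^j\fs^l)=X_\gamma\zeta^js^l$. By Proposition \ref{prop.amplitudes}, there is $L\geq1$ such that $|X(m)|\leq h^{-L|m|}e^{-\mathsf{w}(m)/h}$. By Lemma \ref{lem.series}, we then have, for each $f\in\NN$, for $T$ large and $h$ small,
\begin{equation}\label{eq.norms}
e^{-Tv(f)}\leq\|f\|_T\leq Ce^{-Tv(f)}\,,\qquad|X(f)|\leq h^{-C}e^{-v(f)/h}\,.
\end{equation}

Since $\CC$ is not compact, $H_1(\CC^\circ;\Z)$ is freely generated by $\ell_1,\dots,\ell_g$ and by small loops around the ramification points, around $a$ and around $b$. Let $\mathsf{hol}$ be the character sending them to $[\gamma_1],\dots,[\gamma_g]$, $-1$, $\fz$ and $\fz^{-1}$, respectively. Then $X\circ\mathsf{hol}$ is the holonomy of the WKB solutions.

For $P\in\Sigma^\circ$, let $L_P$ be the free $\NN$-module of rank one generated by the paths $c$ of $\CC^\circ$ from the class of $P_a$ to that of $P$, with the relations $\langle c\rangle=\mathsf{hol}(c-c')\langle c'\rangle$. Away from the turning points, we let $V_x=\bigoplus L_P$, the sum being over the $d$ points $P$ above $x$. This is a local system. The evaluation sends $f\langle c\rangle$ to $X(f)$ times the continuation of $\psi_0$ along $c$. The equalities $L_P=L_{-P}$ define an involution $\iota:V_x\to V_{-x}$, which is evaluated as $\psi\mapsto J\psi(-\cdot)$.

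We only use bases $(\langle c_j\rangle)$ of $V_x$ in which each $c_j$ lifts to a path of $\Sigma^\circ$ from $P_a$ to the $j$-th point above $x$. The changes of basis then have even entries, whereas $\iota$ has odd entries. For a linear map $Z$ between sums of some of the $L_P$ above $x$, we let
\[v_x(Z)=\min_{i,j}\left(v(Z_{ij})+\varphi_i(x)-\varphi_j(x)\right),\qquad\varphi_j(x)=\Im\int_{c_j}\xi\,\dd x\,.\]
This does not depend on the basis. Under parallel transport, $\dd\varphi_j=\Im(\xi_j\dd x)$. We have $v_x(ZZ')\geq v_x(Z)+v_x(Z')$. If $v_x(Z)>0$, then $\Id+Z$ is invertible, by \eqref{eq.norms} and a Neumann series.

Above the arc $[y_k,y_{k+1}]$, we identify the evaluation of $V$ with the space of local solutions in Proposition \ref{prop.connection} (i), by $\psi_k\mapsto w_k$ and $\psi_{k+1}\mapsto w_{k+1}$. When passing through $y_k$, the element of $V$ representing a given local solution is multiplied by $\Id+K_{y_k}$. Here $K_{y_k}$ has a single non-zero entry, which sends $\psi_{k-1}$ to $\psi_k$ if $\varkappa=1$, and to $s_k\psi_k$ if $\varkappa=2$. Replacing $s,t,\zeta$ by $\fs,\ft,\fz$, we view $K_{y_k}$ as an endomorphism of $V_{y_k}$ with even entries. Our choice of weights gives
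\[v_{y_k}(K_{y_k})=\Im\int_{x_c}^{y_k}(\xi-\xi')\,\dd x>0\,.\]

\subsection{Statement}

Let $\Omega$ be the closed disc $\overline{D}(0,R)$ deprived of the open discs of radius $r$ centered at the turning points and at $0$. We take $r$ small and $R$ large. In particular, only the discs centered at $0$ and $\pm x_r$ meet $\R$. A point $x$ with $|x|=R$ is an \emph{exit} for the pair of sheets $(i,j)$ if
\[\Im\left((\theta_i-\theta_j)x^2\right)>\tfrac12|\theta_i-\theta_j|R^2\,.\]
Along the outgoing ray from such a point, the derivative of $\varphi_i-\varphi_j$ is at least $c|x|$.

Consider a triangulation of $\Omega$, symmetric under $x\mapsto-x$, in which the $y_k$ are vertices and $\Omega\cap\R$ is a union of edges. We orient the edges symmetrically, and we add the outgoing ray from each vertex of the outer circle. The \emph{faces} of this graph are triangles, discs and unbounded sectors. We put a copy of $V$ on each triangle and on each sector, and also on the inner side of each arc of the small circles. Given a flat section $U_e$ of $\mathrm{End}\,V$ along each edge $e$, we glue these copies by applying $\Id+U_e$ when $e$ is crossed from right to left. The \emph{monodromy} at a vertex $y$ is the ordered product of the $(\Id+U_e)^{\pm1}$ met when turning around $y$, together with $(\Id+K_y)^{\pm1}$ if $y$ is one of the $y_k$.

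\begin{proposition}\label{prop.gluing}
If the triangulation is fine enough, there exist $U_e$ with even entries, satisfying $\iota U_e=U_{-e}\iota$, such that:
\begin{enumerate}[\rm (i)]
\item $v_x(U_e)>0$ for all $x\in e$;
\item on a ray, an off-diagonal entry $(i,j)$ of $U_e$ vanishes unless the ray starts from an exit for $(i,j)$;
\item the monodromy at every vertex is the identity.
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop.gluing}}

\subsubsection{Going uphill}
Let $\widehat\Omega$ be the set of the $(x,\xi,\xi')$, where $x\in\Omega$ and $\xi\neq\xi'$ are roots of $p(x,\cdot)$. It is a finite covering of $\Omega$, to which we lift the triangulation and the exits. We denote by $\phi$ a local primitive of $\Im((\xi-\xi')\dd x)$.

\begin{lemma}\label{lem.uphill}
Let $r$ be small enough, $R$ large enough, and then $\eta>0$. If the triangulation is fine enough, each vertex of $\widehat\Omega$ is the origin of a path of edges along which $\phi$ oscillates by less than $\eta$, and which ends either at an exit or at a vertex where $\phi$ is strictly larger than at the origin.
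\end{lemma}

\begin{proof}
We first show that every local maximum of $\phi$ on $\widehat\Omega$ is an exit. Let $g=\xi-\xi'$. As $g\neq0$, there is no local maximum in the interior. On a boundary circle $x=x_c+\varrho e^{i\vartheta}$, we have
\[\partial_\vartheta\phi+i\varrho\,\partial_\varrho\phi=(x-x_c)g\,.\]
At a local maximum, this number equals $i\kappa$ with $\kappa\in\R\setminus\{0\}$. On a small circle, we must have $\kappa<0$, and then
\[\partial_\vartheta^2\phi=-\kappa\Re\left(1+(x-x_c)g'/g\right)>0\,,\]
since $(x-x_c)g'/g$ tends to $0$, $\frac12$ or $1$ as $r\to0$. This is a contradiction. On the outer circle, we must have $\kappa>0$. As $xg=(\theta_i-\theta_j)x^2(1+\OO(1/R))$, the point is an exit.

Assume now that the conclusion fails at some vertices $Y_l$ of triangulations whose mesh tends to $0$. We may assume that $Y_l\to Y$. Choose a coordinate disc or half-disc around $Y$ on which $\phi$ oscillates by less than $\eta$. It contains a point $Y'$ which is an exit or satisfies $\phi(Y')>\phi(Y)$. For large $l$, the edges of the triangles meeting the segment $[Y_l,Y']$ form a connected graph inside this neighborhood. This graph joins $Y_l$ to vertices tending to $Y'$, which can be taken on the outer circle if $Y'$ is an exit. Both conditions on $Y'$ being open, we get a contradiction.
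\end{proof}

\subsubsection{A fixed point}
Let $\varepsilon>0$ be the minimum of the $v_y(K_y)$, and set $K_y=0$ at the vertices other than the $y_k$. To each vertex $y$ and each pair of sheets $i\neq j$ above it, we attach a path given by Lemma \ref{lem.uphill} with $\eta=\varepsilon/4$. If it ends at an exit, we prolong it by the ray. To each pair $(i,i)$, we attach any path of edges going to the outer circle, prolonged by the ray. We make these choices symmetrically.

Let $Q=(Q_y)$ be a symmetric family of endomorphisms of the $V_y$ with even entries. We transport each entry of each $Q_y$ along its path. We let $U_e(Q)$ be the sum of the entries passing through $e$, with the sign $+$ or $-$ according to whether the path follows the orientation of $e$ or not. Then (ii) holds, and
\[\sum_{e\text{ leaving }y}U_e(Q)-\sum_{e\text{ entering }y}U_e(Q)=Q_y-(\mathscr{S}Q)_y\,,\]
where $(\mathscr{S}Q)_y$ is the sum of the entries whose paths end at $y$. With symmetric choices of the initial faces, the counterclockwise monodromy at $y$ is
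\[\Id+Q_y-(\mathscr{S}Q)_y\pm K_y+\mathscr{M}_y(Q)\,,\]
where $\mathscr{M}_y$ gathers the terms of degree at least two in $K_y$ and the $U_e(Q)$. Thus (iii) reads
\begin{equation}\label{eq.fixed}
Q=\mathscr{S}Q\mp K-\mathscr{M}(Q)\,.
\end{equation}

Fix a basis at each vertex, and use the submultiplicative norms
\[\|Z\|=\sum_{i,j}\|Z_{ij}\|_T\,e^{-T(\varphi_i(y)-\varphi_j(y))}\,,\qquad\|Q\|=\max_y\|Q_y\|\,.\]
The transport of an entry from $y$ to $y'$ multiplies its norm by at most $Ce^{-T(\phi(y')-\phi(y))}$, with $\phi=0$ for the diagonal entries. Here and below, the constants do not depend on $T$. Since there are finitely many paths, there is $c>0$ such that
\[\|\mathscr{S}Q\|\leq Ce^{-cT}\|Q\|\,,\qquad\|U_e(Q)\|\leq Ce^{\varepsilon T/4}\|Q\|\,,\qquad\|K\|\leq Ce^{-\varepsilon T}\,.\]
On the ball $\|Q\|\leq e^{-3\varepsilon T/4}$, we have $\|U_e(Q)\|\leq Ce^{-\varepsilon T/2}$. Hence $\|\mathscr{M}(Q)\|\leq Ce^{-\varepsilon T}$, and the Lipschitz constant of $\mathscr{M}$ is at most $Ce^{-\varepsilon T/4}$. For $T$ large, the right-hand side of \eqref{eq.fixed} is therefore a contraction of this ball, and it preserves symmetry and evenness. By the first inequality in \eqref{eq.norms}, which holds for all $T>0$, its fixed point satisfies $v_y(Q_y)\geq3\varepsilon/4$. Thus $v_x(U_e)\geq\varepsilon/2$ along $e$. \qed

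\section{Exact solutions}\label{sec.exact}

For $h$ small and $\beta\in\mathscr{U}$, we evaluate the gluing of Proposition \ref{prop.gluing}. We fill the discs with the local solutions of Proposition \ref{prop.connection}, and with the WKB solutions for $D(0,r)$. This gives a local system $\mathscr{E}$ of rank $d$ on the whole plane, which is therefore trivial. The involution $\iota$ acts on its global sections, and we say that a section has parity $\pm$ if it is an eigenvector for $\pm1$.

For real $x\neq\pm x_r$, we write $V_x=V_x^\uparrow\oplus V_x^\downarrow$, where the summands correspond to the sheets with $\Im\xi>0$ and $\Im\xi<0$. A section of $\mathscr{E}$ is \emph{decaying} if it belongs to the evaluation of $V^\uparrow$ in the sector lying just above $[R,+\infty)$.

\begin{proposition}\label{prop.exact}
For $h$ small enough, there is a holomorphic map $\Phi_h:\mathscr{U}\to\mathfrak{B}$, with $\Phi_h(\beta)=\beta+\OO(h)$, having the following property. If $\mathscr{E}$ has a non-zero decaying section of parity $\pm$, then the system $hD_xu=(A_0+h\Phi_h(\beta))u$ has a non-zero solution of parity $\pm$ with Gaussian decay on $\R$.
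\end{proposition}

\subsection{An approximate fundamental matrix}

We first absorb the diagonal parts of the jumps on the rays, which do not decay at infinity. For each ray $e$, let $\Delta_e=\ln(\Id+X(\mathrm{diag}\,U_e))$. It is exponentially small, and $\Delta_{-e}=\Delta_e$. On the sectors, let
\[\mathsf{D}(x)=\exp\bigg(\frac{\ln x}{2\pi i}\sum_e\Delta_e-\sum_{0\leq\arg e<\arg x}\Delta_e\bigg)\,,\qquad0<\arg x<2\pi\,.\]
This diagonal matrix is even in $x$, and it is multiplied by $e^{-\Delta_e}$ when $e$ is crossed counterclockwise. In the sectors, we multiply the WKB solutions of the $j$-th sheet by $\mathsf{D}_{jj}$. This does not affect \eqref{eq.approx}.

A basis of global sections of $\mathscr{E}$ now gives, for each face $f$, an invertible matrix $\Psi_f$, holomorphic in the $\delta$-neighborhood of $f$ and satisfying \eqref{eq.approx}. We claim that, for some $\delta>0$ independent of $h$, we have on the overlaps
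\begin{equation}\label{eq.overlap}
\Psi_{f'}\Psi_f^{-1}=\Id+\OO(h^2e^{-|x|})\,.
\end{equation}
The exponential factor of the WKB solution associated with $\langle c_j\rangle$ has modulus $e^{-\varphi_j/h+\OO(\langle x\rangle)}$. Near a bounded edge, \eqref{eq.overlap} thus follows from \eqref{eq.norms} and Proposition \ref{prop.gluing} (i), combined with Proposition \ref{prop.connection} (ii) on the small circles. Near a ray, the diagonal of the jump has become the identity. The other non-zero entries satisfy $v_x\geq c|x|^2$ in a $\delta$-neighborhood of the ray, by Proposition \ref{prop.gluing} (i) and (ii). Near a vertex, we compose finitely many of these estimates.

Let $(\chi_f)$ be a symmetric partition of unity subordinate to these neighborhoods, with bounded derivatives, and let $\Upsilon=\sum_f\chi_f\Psi_f$. By \eqref{eq.overlap} and the Cauchy inequalities, we have, near each face,
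\[\Upsilon=(\Id+E_f)\Psi_f\,,\qquad E_f=\OO(h^2e^{-|x|})\ \text{ with all its derivatives}\,.\]
Hence $\mathsf{E}=(\overline\partial\Upsilon)\Upsilon^{-1}$ and its derivatives are $\OO(h^2e^{-|x|})$.

\subsection{Proof of Proposition \ref{prop.exact}}

Let $\mathscr{T}$ be the convolution by $1/(\pi x)$ on $\C$. It is a right inverse of $\overline\partial$, it commutes with the derivatives, and it sends $\OO(e^{-|x|})$ to $\OO(\langle x\rangle^{-1})$. The equation $\mathsf{R}=\Id-\mathscr{T}(\mathsf{R}\mathsf{E})$ is thus solved by a Neumann series in the space of bounded functions with bounded continuous first derivatives, and
\[\mathsf{R}=\Id+\OO(h^2\langle x\rangle^{-1})\,,\qquad\partial\mathsf{R}=\OO(h^2)\,.\]
The matrix $Y=\mathsf{R}\Upsilon$ is invertible and satisfies $\overline\partial Y=0$. Near each face, $Y=M_f\Psi_f$, where $M_f$ satisfies the same estimates as $\mathsf{R}$. Since $A=\OO(\langle x\rangle)$, we deduce from \eqref{eq.approx} that
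\[(hD_xY)Y^{-1}-A=\OO(h^2)\quad\text{uniformly on }\C\,.\]
By Liouville's theorem, this entire function is a constant, which we write $h(\Phi_h(\beta)-\beta)$. It depends holomorphically on $\beta$.

If $\mathscr{J}$ is the matrix of $\iota$ in the chosen basis, then $\Upsilon(-x)=J\Upsilon(x)\mathscr{J}$. By uniqueness, $\mathsf{R}(-x)=J\mathsf{R}(x)J$, so that $Y(-x)=JY(x)\mathscr{J}$. It follows that $\Phi_h(\beta)\in\mathfrak{B}$, and that sections of parity $\pm$ give solutions of parity $\pm$. A decaying section gives a solution with Gaussian decay at $+\infty$, because $M_f$ is bounded, and then at $-\infty$ by parity. \qed

\section{The interaction term}\label{sec.inter}

\subsection{The formal quantization condition}\label{sec.formal}

\begin{proposition}\label{prop.formal}
There exists $F\in\NN$, involving only the monomials $[\gamma]$ and satisfying $v(\ft F)>0$, such that the following holds for $h$ small enough and $\beta\in\mathscr{U}$. If $s=X(F)$, then $\mathscr{E}$ has a non-zero decaying section of parity $+$. If $s=X(F^\sharp)$, it has one of parity $-$.
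\end{proposition}

\begin{proof}
We follow the upper side of the real axis, from $0$ and from $+\infty$ towards $x_r$.

At $x=0$, $\iota$ exchanges $V^\uparrow$ and $V^\downarrow$. Its fixed points form the graph of $Z=\iota:V^\downarrow\to V^\uparrow$, and $v_0(Z)=0$. Moving to the right strictly increases the valuation of each entry of such a map. When an edge is crossed, we apply a matrix $\Id+U$ with $v_x(U)>0$. The graph of $Z$ becomes that of
\begin{equation}\label{eq.graph}
Z'=\left(U_{\uparrow\downarrow}+(\Id+U_{\uparrow\uparrow})Z\right)\left(\Id+U_{\downarrow\downarrow}+U_{\downarrow\uparrow}Z\right)^{-1},
\end{equation}
and $v_x(Z)>0$ implies $v_x(Z')>0$. We reach the inner side of the arc $[y_1,y_2]$ around $x_r$ with the graph of a map $Z^-$ such that $v_{x_r-r}(Z^-)>0$. In the same way, starting from $V^\uparrow$ at $+\infty$, we reach the inner side of $[y_0,y_1]$ with the graph of a map $Z^+:V^\uparrow\to V^\downarrow$ such that $v_{x_r+r}(Z^+)>0$.

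Choose a flat basis of $V$ along the upper half-circle, whose elements $\mathsf{e}_a,\mathsf{e}_b$ on the branches $a,b$ correspond to $\psi_0,\psi_1$. The $\varphi_j$ extend to the disc, and
\[\varphi_a(x_r)-\varphi_b(x_r)=\mathsf{w}(\fs)\,,\qquad v_{x_r}(Z^\pm)>0\,.\]
The branch $a$ is an upper sheet to the right of $x_r$ and a lower sheet to the left, and conversely for $b$. The other sheets keep their type. We look for a vector $c=\mathsf{e}_a+c_b\mathsf{e}_b+c_\uparrow+c_\downarrow$, where $c_\uparrow,c_\downarrow$ are carried by these other sheets. The system
\[c_\downarrow=\left(Z^+(\mathsf{e}_a+c_\uparrow)\right)_\downarrow\,,\qquad c_\uparrow=\left(Z^-(\mathsf{e}_a+c_\downarrow)\right)_\uparrow\]
is solved by a Neumann series. We let $c_b=(Z^+(\mathsf{e}_a+c_\uparrow))_b$ and
\begin{equation}\label{eq.Xi}
\Xi=\left(Z^-(\mathsf{e}_a+c_\downarrow)\right)_b-\left(Z^+(\mathsf{e}_a+c_\uparrow)\right)_b\in\NN\,.
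\end{equation}
Then $v(\Xi)>\mathsf{w}(\fs)$, the vector $c$ belongs to the graph of $Z^+$, and $c+\Xi\mathsf{e}_b$ to that of $Z^-$. On the other hand, $(\Id+K_{y_1})c=c+\fs\mathsf{e}_b$. Hence, if $s=X(\Xi)$, the evaluation of $c$ extends to a decaying section of parity $+$, which is not zero.

The automorphism $\sharp$ changes $\iota$ into $-\iota$ and fixes all the other matrices used above. Thus, if $s=X(\Xi^\sharp)$, we get a section of parity $-$. We conclude with Lemma \ref{lem.substitution}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.exact}}

We let $\mathsf{F}=\ft F=\sum n_\gamma[\gamma]$. The properties of its support follow from Proposition \ref{prop.formal} and Lemma \ref{lem.series}.

Given $q$ and $n$, we choose $\mathscr{U}$ containing the $\beta(\mu,0)$ for $|\mu-\mu_n|\leq\omega/2$. By the Cauchy inequalities, $\Phi_h$ is $\OO(h)$-close to the identity in the $C^1$ sense on any smaller concentric ball. Thus
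\[\widetilde\beta(\mu,h)=\Phi_h^{-1}(\beta(\mu,h))=\beta(\mu,0)+\OO(h)\]
is well defined and holomorphic in $\mu$. We let $\nu(\mu,h)$ and $X_\gamma(\mu,h)$ be the values of $\nu$ and $X_\gamma$ at $\widetilde\beta(\mu,h)$. Their asymptotics are given by Proposition \ref{prop.amplitudes}.

By \eqref{eq.norms}, $X(\mathsf{F})$ and $X(\mathsf{F}^\sharp)$ are exponentially small. By Rouch\'e's theorem, \eqref{eq.exact} has a unique solution $\mu^\pm$ in $D(\mu_n,\omega/4)$, and it is simple. Since $e^{2\pi i\nu}-1=st$ and $t\neq0$, this equation means that $s=X(F)$, respectively $s=X(F^\sharp)$. By Propositions \ref{prop.formal} and \ref{prop.exact} and Lemma \ref{lem.system}, $h\mu^\pm$ is an eigenvalue of $\mathscr{L}_h$ with an eigenfunction of parity $\pm$. Therefore $h\mu^\pm=\lambda_n^\pm$. \qed

\subsection{The interaction does not vanish}

We write $\mathsf{F}=\mathsf{F}_{\rm even}+\mathsf{F}_{\rm odd}$.

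\begin{proposition}\label{prop.nonzero}
We have $\mathsf{F}_{\rm odd}\neq0$.
\end{proposition}

The proof relies on the following lemma, in which $h>0$ is fixed.

\begin{lemma}\label{lem.moments}
Let $B\in M_d(\C)$ and let $\Lambda:\R\to M_d(\C)$ be a solution of $hD_x\Lambda=[\Theta x+B,\Lambda]$ such that $e^{|x|}\Lambda$ is integrable. If $\int\Lambda\,\dd x=0$, then $\Lambda=0$.
\end{lemma}

\begin{proof}
The moments $\Lambda_j=\int x^j\Lambda\,\dd x$ satisfy
\begin{equation}\label{eq.moments}
ihj\Lambda_{j-1}=[\Theta,\Lambda_{j+1}]+[B,\Lambda_j]\,,\qquad j\geq0\,.
\end{equation}
Assume that $\Lambda_0=\dots=\Lambda_{k-1}=0$, with $k\geq1$. Taking $j=k-1$, we see that $\Lambda_k$ commutes with $\Theta$, so that $\Lambda_k=\mathrm{diag}(\delta_1,\dots,\delta_d)$. Taking $j=k$, we get, for $l\neq l'$,
\[(\Lambda_{k+1})_{ll'}=B_{ll'}\kappa_{ll'}\,,\qquad\kappa_{ll'}=\frac{\delta_l-\delta_{l'}}{\theta_l-\theta_{l'}}=\kappa_{l'l}\,.\]
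The diagonal of \eqref{eq.moments} for $j=k+1$ then gives
\[ih(k+1)\delta_l=\sum_{l'\neq l}B_{ll'}B_{l'l}(\kappa_{l'l}-\kappa_{ll'})=0\,.\]
Hence all the moments vanish, and so does the Fourier transform of $\Lambda$, which is analytic.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.nonzero}]
Assume that $F=F^\sharp$. We fix $q$, $n$ and a small $h$. Then $\mu^+=\mu^-$, and we let $\beta_*=\beta(\mu^+,h)$. Since the root $\mu^+$ is simple, the equation $s=X(F)$ defines a smooth hypersurface of $\mathfrak{B}$ near $\widetilde\beta(\mu^+,h)$. Its image by $\Phi_h$ is a smooth hypersurface $\mathscr{Z}$ through $\beta_*$. By Propositions \ref{prop.formal} and \ref{prop.exact}, for all $\beta\in\mathscr{Z}$, the kernel of
\[\mathscr{D}_\beta=hD_x-A_0-h\beta:\{u\in H^1(\R)^d:xu\in L^2\}\to L^2(\R)^d\]
contains non-zero elements of both parities, with Gaussian decay.

Let $\mathscr{D}^\pm_\beta$ be the restriction of $\mathscr{D}_\beta$ acting from the functions of parity $\pm$ to those of parity $\mp$. It is Fredholm with index $0$. Indeed, it is a compact perturbation of the restriction of $hD_x-\Theta x$. The kernel and the cokernel of the latter are spanned by Gaussians, and have dimensions
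\[\#\{j:J_{jj}=\pm1,\ \Im\theta_j>0\}\,,\qquad\#\{j:J_{jj}=\mp1,\ \Im\theta_j<0\}\,.\]
Both are equal to $d/2-\#\{j:J_{jj}=\pm1,\ \Im\theta_j<0\}$.

By Lemma \ref{lem.system} and the harmonic approximation, $\ker\mathscr{D}^\pm_{\beta_*}$ is spanned by one function $u_\pm$. The range is thus the annihilator of one row vector $g_\pm\in L^2$, with $g_\pm(-x)=\mp g_\pm(x)J$. This vector solves the transposed system $-hD_xg=g(A_0+h\beta_*)$. The Lyapunov--Schmidt reduction provides a holomorphic function of $\beta$ near $\beta_*$, which vanishes exactly when $\mathscr{D}_\beta^\pm$ is not injective, and whose differential at $\beta_*$ is a non-zero multiple of
\[\dot\beta\mapsto\int g_\pm\dot\beta u_\pm\,\dd x=\tr\left(\dot\beta\int u_\pm g_\pm\,\dd x\right).\]
These two linear forms vanish on the hyperplane $T_{\beta_*}\mathscr{Z}$, so that they are linearly dependent. We thus find $(c_+,c_-)\neq0$ such that $\Lambda=c_+u_+g_++c_-u_-g_-$ satisfies $\tr(\dot\beta\int\Lambda)=0$ for all $\dot\beta\in\mathfrak{B}$.

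As $\Lambda(-x)=-J\Lambda(x)J$, the matrix $\int\Lambda$ and its adjoint belong to $\mathfrak{B}$. Hence $\int\Lambda=0$, and Lemma \ref{lem.moments} gives $\Lambda=0$. This is impossible, since $u_+(x)$ and $u_-(x)$ are linearly independent and $g_\pm(x)\neq0$ for all $x$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

By Proposition \ref{prop.nonzero}, $\mathsf{S}=v(\mathsf{F}_{\rm odd})$ is finite and positive. Let $\mathscr{G}$ be the finite set of the odd classes such that $n_\gamma\neq0$ and $\Im S_\gamma=\mathsf{S}$.

By \eqref{eq.exact}, $\nu(\mu^\pm,h)-n$ is exponentially small. Hence $\mu^\pm=\mu_n+\OO(h)$ and $\widetilde\beta(\mu^\pm,h)=\beta(\mu_n,0)+\OO(h)$. With Proposition \ref{prop.amplitudes} and \eqref{eq.norms}, we get, at both points $\mu^\pm$ and for some $c>0$,
\[X(\mathsf{F}_{\rm odd})=i\sum_{\gamma\in\mathscr{G}}\epsilon_\gamma n_\gamma\mathsf{A}_{\gamma,n}(h)(1+\OO(h))+\OO(e^{-(\mathsf{S}+c)/h})\,.\]
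The last term can be absorbed in the other remainders. The function $\mathsf{G}=e^{2\pi i\nu}-1-X(\mathsf{F}_{\rm even})$ satisfies $\partial_\mu\mathsf{G}=2\pi i/\omega+\OO(h)$ between $\mu^+$ and $\mu^-$, and \eqref{eq.exact} reads $\mathsf{G}=\pm X(\mathsf{F}_{\rm odd})$ at $\mu^\pm$. Subtracting the two equations, we obtain
\[\frac{2\pi i}{\omega}(\mu^+-\mu^-)=2i\sum_{\gamma\in\mathscr{G}}\epsilon_\gamma n_\gamma\mathsf{A}_{\gamma,n}(h)(1+\OO(h))\,.\]
This is the result, with $N_\gamma=-\epsilon_\gamma n_\gamma$. \qed

\subsection{Proof of Corollary \ref{cor.optimal}}

Up to a positive factor, we have
\[f_n(u)=\sum_{\gamma\in\mathscr{G},\ k(\gamma)=\mathsf{k}}N_\gamma C_\gamma^{n+\frac12}e^{-iI_\gamma(q)}e^{iu\Re S_\gamma}\,.\]
Two classes in this sum differ by a non-zero element of $H_1(\CC;\Z)$. By Lemma \ref{lem.periods}, the linear forms $I_\gamma$ are pairwise distinct. The coefficient of each frequency is therefore a non-zero entire function of $q$. This proves the first case.

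The polynomials $p$ satisfying our assumptions form a real analytic hypersurface in the space of even polynomials of degree at most $d$, since the constant coefficient is determined by the others. The words ``almost every $p$'' refer to this hypersurface. Over it, the curves $\CC$ form a locally trivial family. A non-zero class $\delta\in H_1(\CC;\Z)$ thus defines locally a real analytic function $p\mapsto S_\delta$. Its derivative in the tangent direction $q-q(\rho)$ is $-I_\delta(q)$, so that it is not constant. Hence, for almost every $p$, all these periods are non-zero. The frequencies in $f_n$ are then pairwise distinct, which proves the second case.

If $f_n\neq0$, its translates lie in a compact set of non-zero trigonometric polynomials with the same frequencies. Each of them has isolated zeros. The measure of $\{|f_n|\leq2c\}$ in a unit interval thus tends to $0$ with $c$, uniformly with respect to the interval. We conclude with \eqref{eq.trigo}. \qed

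\subsection{Proof of Proposition \ref{prop.dominated}}

The hypothesis and the class $\gamma_*$ are stable under small rotations, so that we may use Lemma \ref{lem.position}. Note that $\xi_*(0)=-\overline{\xi_*(0)}$ and that, just to the left of $x_r$, the sheets $\overline{\xi_*}$ and $\xi_*$ are the branches $a$ and $b$.

We follow the difference $Z-Z^\sharp$ in the proof of Proposition \ref{prop.formal}. It equals $2\iota$ at $x=0$. Under transport to the right, the valuation of the entry from $\overline{\xi_*}$ to $\xi_*$ increases strictly less than those of the other entries. Under \eqref{eq.graph}, where $U$ is even, we have
\[Z'-(Z')^\sharp=(\Id+U_{\uparrow\uparrow}-Z'U_{\downarrow\uparrow})(Z-Z^\sharp)(\Id+U_{\downarrow\downarrow}+U_{\downarrow\uparrow}Z^\sharp)^{-1}\,,\]
which does not change the part of lowest valuation. At $x_r$, this part is therefore the single entry $(b,a)$, equal to $\pm2[\gamma_*-\gamma_0]\fz^j$ for some $j$.

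In \eqref{eq.Xi}, $Z^+$ is even, and $\Xi-Z^-_{ba}+Z^+_{ba}$ is a sum of products of at least two entries of $Z^\pm$. Hence $\Xi-\Xi^\sharp$ has the same leading term. With the notation of Lemma \ref{lem.substitution},
\[F-F^\sharp=(\Xi-\Xi^\sharp)(F)+\left(\Xi^\sharp(F)-\Xi^\sharp(F^\sharp)\right),\]
and the valuation of the last term exceeds $v(F-F^\sharp)$, by \eqref{eq.lipschitz} and \eqref{eq.norms}. The leading term of $\mathsf{F}_{\rm odd}$ is thus $\pm[\gamma_*]$. \qed

\appendix

\section{Series with integer coefficients}

We let $|f|_h=\sum_m|f_m|h^{-L|m|}e^{-\mathsf{w}(m)/h}$. This quantity is submultiplicative and dominates the series defining $X(f)$.

\begin{lemma}\label{lem.series}
Let $f\in\NN_{T_0}$. Its support contains finitely many monomials below any given weight. For $T\geq T_0$ and $h$ small enough, we have
\[e^{-Tv(f)}\leq\|f\|_T\leq Ce^{-Tv(f)}\,,\qquad|f|_h\leq h^{-C}e^{-v(f)/h}\,.\]
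\end{lemma}

\begin{proof}
The coefficients being integers, all but finitely many monomials of the support satisfy $2^{|m|}e^{-T_0\mathsf{w}(m)}\leq1$, that is $|m|\leq T_0\mathsf{w}(m)/\ln2$. This proves the first assertion. The lower bound, which holds for all $T>0$, also follows from integrality, and $\|f\|_T\leq e^{-(T-T_0)v(f)}\|f\|_{T_0}$. Finally, apart from finitely many terms, $|f|_h$ is bounded by $\|f\|_T$ with $T=h^{-1}-LT_0|\ln h|/\ln2$.
\end{proof}

If $F\in\NN$ involves only the monomials $[\gamma]$ and $v(\ft F)>0$, we denote by $f(F)$ the result of the substitution $\fs\mapsto F$, $\fz\mapsto1+\ft F$ in $f\in\NN$.

\begin{lemma}\label{lem.substitution}
Let $\Xi\in\NN$ satisfy $v(\Xi)>\mathsf{w}(\fs)$. There exists such an $F$ with $F=\Xi(F)$. For $h$ small enough, $s=X(F)$ implies $s=X(\Xi)$, and $s=X(F^\sharp)$ implies $s=X(\Xi^\sharp)$.
\end{lemma}

\begin{proof}
On the ball $\|F\|_T\leq e^{-T\mathsf{w}(\fs)}/8$, we have $\|\ft F\|_T\leq1/4$ and $\|(1+\ft F)^{\pm1}\|_T\leq4/3$. Thanks to the factor $2^{|m|}$ in the norm, we get, monomial by monomial,
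\begin{equation}\label{eq.lipschitz}
\|\Xi(F)\|_T\leq\|\Xi\|_T\,,\qquad\|\Xi(F)-\Xi(F')\|_T\leq Ce^{T\mathsf{w}(\fs)}\|\Xi\|_T\|F-F'\|_T\,.
\end{equation}
Since $e^{T\mathsf{w}(\fs)}\|\Xi\|_T\to0$, the map $F\mapsto\Xi(F)$ is a contraction of the ball for $T$ large. Its fixed point satisfies $v(\ft F)>0$. As $\ft$ is even, we also have $F^\sharp=\Xi^\sharp(F^\sharp)$.

If $s=X(F)$, then $\zeta=1+st=X(1+\ft F)$. For $h$ small, Lemma \ref{lem.series} gives $|F|_h\leq|\fs|_h$ and $|(1+\ft F)^{\pm1}|_h\leq|\fz^{\pm1}|_h$. The multiple series defining $X(\Xi(F))$ is thus dominated by $|\Xi|_h$, and it can be rearranged. We get $s=X(\Xi(F))=X(\Xi)$. The same argument applies to $F^\sharp$.
\end{proof}

\section{Periods of the energy curve}

\begin{lemma}\label{lem.periods}
For all $\delta\in H_1(\CC;\Z)\setminus\{0\}$, there is a real even polynomial $q$ of degree at most $d-2$ such that $I_\delta(q)\neq0$.
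\end{lemma}

\begin{proof}
The compactified normalization of $\Sigma$ has genus $\frac{(d-1)(d-2)}2-2$ and $d$ points at infinity. Its logarithmic forms, that is the meromorphic forms with at most simple poles at these points and no other pole, thus form a space of dimension $\frac{d(d-1)}2-2$. The forms $q\,\dd\tau$, with $q$ complex, $\deg q\leq d-2$ and $q(\pm\rho)=0$, are logarithmic, and they span a space of the same dimension. They are therefore all the logarithmic forms. Those with $q$ even give all the logarithmic forms on the compactification of $\CC$. By the Hodge decomposition and the existence of differentials of the third kind, these forms and their conjugates span $H^1(\CC;\C)$. One of them has a non-zero period along $\delta$, and we take the real or the imaginary part of the corresponding polynomial.
\end{proof}

\end{document}
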